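# The sharp bound $\mu_k\le k^2\mu_1$ for convex domains and manifolds of nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Neumann eigenvalues of every bounded convex domain in $\mathbb R^n$ satisfy $\mu_k\le k^2\mu_1$ for all $k$, and we determine all cases of equality. This conjecture was previously known for $k\le3$. The inequality also holds on compact weighted manifolds with nonnegative Bakry–Émery Ricci curvature, where it gives the optimal constant in a theorem of Liu. The proof reduces the problem to a Sturm–Liouville problem along the level sets of $u/|\nabla u|$, where $u$ is a first eigenfunction. We also prove $\mu_{k+1}\le4\mu_k$, which confirms a conjecture of Funano.

## 1. Introduction

Throughout, $\Omega$ is one of the following.

* **(a)** A nonempty bounded open convex subset of $\mathbb R^n$ with Lebesgue measure. In this case put $V=0$.
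* **(b)** The interior of a smooth compact connected Riemannian manifold with measure $e^{-V}d\mathrm{vol}$. Here $V$ is smooth, $\mathrm{Ric}+\nabla^2V\ge0$, and the boundary is empty or has nonnegative second fundamental form.

Integrals over $\Omega$ use this measure. Let $L=\Delta-\nabla V\cdot\nabla$, and let $0=\mu_0<\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $-L$, with Neumann conditions if there is a boundary.

### Previous results

On an interval, $\mu_k=k^2\mu_1$. It has been conjectured that $\mu_k\le k^2\mu_1$ for all convex domains. The case $k=2$ goes back to Ashbaugh and Benguria [3] and is Problem 10 in Ashbaugh's list [1]. The general case is recorded with Conjecture 3.2 of the AIM list [4], which is attributed to Henrot. See [10] for this history.

The best previous results are the following.

* Tang and Zhang [10] proved in 2026 that $\mu_2\le4\mu_1$ and $\mu_3\le9\mu_1$ for convex domains, using polynomials in a first eigenfunction. They left $k\ge4$ open.
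* For general $k$, Liu [9] proved $\mu_k\le Ck^2\mu_1$ with a universal constant, improving bounds of Funano–Shioya and Funano. For closed weighted manifolds his constant is $(16e/(e-1))^2\approx641$.
* For consecutive eigenvalues of convex domains, Funano [8] proved $\mu_{k+1}\le Cn^4\mu_k$. He conjectured that the factor $n^4$ can be removed.

### New results

**Theorem 1.** *In both settings (a) and (b),*
$$\mu_k\le k^2\mu_1\qquad\text{for every }k\ge1 .$$

**Theorem 2.** *Let $k\ge2$. If $\mu_k=k^2\mu_1$, then $|\nabla u|^2+\mu_1u^2$ is constant for some first eigenfunction $u$. In setting (a) with $n\ge2$, equality holds if and only if $\Omega$ is congruent to $(0,\ell)\times\Omega'$, where $\Omega'\subset\mathbb R^{n-1}$ is convex and $\mu_1(\Omega')\ge k^2\pi^2/\ell^2$.*

Equality also occurs on closed manifolds of every dimension $n\ge2$. Take the product of $\mathbb R/2\pi\mathbb Z$ with a sufficiently small round $S^{n-1}$, and divide by $(z,z')\mapsto(-z,-z')$.

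We add a complement with a much shorter proof.

**Theorem 3.** *In both settings, if $\mu>0$ is an eigenvalue, then there is an eigenvalue in $(\frac43\mu,4\mu]$. In particular $\mu_{k+1}\le4\mu_k$ for all $k\ge1$.*

The constant $4$ is attained on an interval with $k=1$. Bonifacio and Hinterbichler [6, 7] obtained this ratio bound for certain closed Einstein manifolds, and our proof of Theorem 3 follows their idea of a sum rule for the square of an eigenfunction.

### Method

We start from an idea of Benson [5], who builds on work of Buser and Agol. He pushes the Rayleigh quotient forward along the level sets of one function, controls the resulting weights by curvature, and bounds the whole spectrum by that of a Sturm–Liouville problem. His function is the distance to a Cheeger minimizer, and his curvature input is the Heintze–Karcher inequality.

We use the function $u/|\nabla u|$ and Bochner's inequality instead. Our test functions have the form
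$$|\nabla u|^{k^2/2}\,g\big(u/|\nabla u|\big).$$
By homogeneity, the weights satisfy a closed system of ordinary differential equations driven by two unknown nonnegative measures (§3). We then construct a lower barrier for the Prüfer angle that is valid whatever these measures are (§5). Prüfer angles were used for eigenvalue ratios in one dimension by Ashbaugh and Benguria [2].

## 2. The curvature input

**Lemma 4.** *Every eigenvalue $\mu>0$ has a real eigenfunction $u\not\equiv0$ such that $u$ and $w=|\nabla u|$ belong to $H^1\cap L^\infty$ and*
$$\int\nabla\Phi\cdot\nabla u=\mu\int\Phi u\qquad(\Phi\in H^1),\tag{1}$$
$$\int\nabla\Phi\cdot\nabla w\le\mu\int\Phi w\qquad(0\le\Phi\in H^1).\tag{2}$$

*Proof.* In setting (b), eigenfunctions are smooth up to the boundary. Put $w_\varepsilon=(w^2+\varepsilon)^{1/2}$. Since $|\nabla w_\varepsilon|\le|\nabla^2u|$, Bochner's formula gives
$$w_\varepsilon Lw_\varepsilon=\tfrac12L(w^2)-|\nabla w_\varepsilon|^2\ge-\mu w^2 .$$
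Thus $Lw_\varepsilon\ge-\mu w$. On the boundary, with outer normal $\nu$, we have $\partial_\nu w^2=-2\,\mathrm{II}(\nabla u,\nabla u)\le0$. Integrating by parts and letting $\varepsilon\to0$ gives (2).

In setting (a), choose smooth convex domains $\Omega_i\supset\Omega$ converging to $\Omega$ in Hausdorff distance. They satisfy a uniform cone condition, and hence a uniform Sobolev inequality $H^1\subset L^r$ for some $r>2$. In particular
$$\|f\|_{L^2(\Omega_i\setminus\Omega)}\le o(1)\|f\|_{H^1(\Omega_i)}$$
uniformly in $f$. The min–max principle now gives $\mu_j(\Omega_i)\to\mu_j(\Omega)$ for each $j$: restrict eigenfunctions to $\Omega$ for one inequality, and use test functions from $C^\infty(\mathbb R^n)$ for the other.

Let $\mu=\mu_j(\Omega)$, let $u_i$ be a normalized $j$-th eigenfunction of $\Omega_i$, and put $w_i=|\nabla u_i|$. By (1) and (2) on $\Omega_i$, both are uniformly bounded in $H^1(\Omega_i)$. By Moser iteration they are uniformly bounded in $L^\infty$. Along a subsequence, $u_i\to u\not\equiv0$ weakly in $H^1(\Omega)$ and smoothly on compact subsets. Hence $w_i\to|\nabla u|$ weakly in $H^1(\Omega)$.

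For $\Phi\in C^\infty(\mathbb R^n)$, the integrals over $\Omega_i\setminus\Omega$ in (1) and (2) tend to zero by Cauchy–Schwarz. So both relations pass to the limit, and they extend to $H^1(\Omega)$ by density. ∎

In §§3–7 we rescale so that $\mu_1=1$, and take $u,w$ from Lemma 4 with $\mu=1$. We fix an integer $k\ge2$ and put
$$\lambda=k^2,\qquad s=\lambda/2,\qquad m=\lambda-1 .$$
All test functions below are locally Lipschitz functions of the bounded pair $(u,w)\in\mathbb R\times[0,\infty)$, so they belong to $H^1$.

## 3. The level sets of $u/|\nabla u|$

On the open set $\{w>0\}$ define
$$\xi=\frac uw,\qquad \omega=\frac{\nabla u}w,\qquad Y=\frac{\nabla w}w .$$
Then $|\omega|=1$ and $\omega=\nabla\xi+\xi Y$. For a function $G$ on this set, let $[G]$ be the measure on $\mathbb R$ given by
$$\int_{\mathbb R}\phi\,d[G]=\int_{\{w>0\}}\phi(\xi)\,G\,w^\lambda .$$
We write $x$ for the variable on $\mathbb R$. Set
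$$M=[1],\qquad N=[\omega\cdot Y],\qquad X=[|Y|^2],$$
$$J=[\omega\cdot\nabla\xi],\qquad I=[Y\cdot\nabla\xi],\qquad S=[|\nabla\xi|^2].$$
These measures are locally finite, because $w\in H^1\cap L^\infty$ and $\lambda\ge2$. They satisfy
$$J=S+xI,\qquad N=I+xX,\qquad M=J+xN.\tag{3}$$

For $\phi\in C_c^\infty(\mathbb R)$, take $\Phi=w^m\phi(\xi)$, extended by zero to $\{w=0\}$. Its gradient is $w^m(m\phi(\xi) Y+\phi'(\xi)\nabla\xi)$. So (1) and (2) say that, as distributions,
$$J'=mN-xM,\qquad I'=mX-M+K,\tag{4}$$
where $K$ is a nonnegative Radon measure.

Hence $I,J,S$ have densities of locally bounded variation, which we denote by the same letters. From (3) and (4),
$$xJ'+mJ=(m-x^2)M,\qquad S'=(m-1)I-xK.\tag{5}$$

**Lemma 5.** *The functions $J$ and $S$ are bounded below by positive constants on compact intervals. If $R>0$ and $J$ is continuous at $\pm R$, then*
$$R^mJ(\pm R)\le\int_{\{\pm u>Rw\}}|u|^\lambda .\tag{6}$$

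*Proof.* Replacing $u$ by $-u$ reflects $J$ and $S$, so it suffices to consider $x\ge0$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,R]$ and equal to $1$ near $+\infty$. Use $\Phi=u_+^m\chi(u/w)$ in (1), where $\chi(u/w)=1$ if $w=0<u$. This gives
$$\int x^m\chi'J\,dx=\int_{\{u>0\}}\chi(u/w)\,u^{m-1}(u^2-mw^2).$$
Letting $\chi$ tend to the indicator of $(R,\infty)$ through nondecreasing functions, we obtain
$$R^mJ(R+)=\int_{\{u>Rw\}}u^{m-1}(u^2-mw^2).\tag{7}$$
This proves (6).

The set $\{u>Rw\}$ has positive measure for every $R>0$. Otherwise (1) would give
$$\int u_+^{q+1}=q\int u_+^{q-1}w^2\ge qR^{-2}\int u_+^{q+1}$$
for all $q>1$, which is impossible since $u_+\not\equiv0$. So the right side of (7) is positive and nonincreasing for $R\ge\sqrt m$.

Since $u$ changes sign, there is a small interior ball on which $u>0$ and whose boundary contains a zero of $u$. By Hopf's lemma, $w>0$ at that zero. Near this point $\xi$ is smooth, and at the point $\xi=0$ and $|\nabla\xi|=1$. Therefore $M\ge c\,dx$ near $0$ for some $c>0$. For $0<R\le\sqrt m$, (5) now gives
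$$R^mJ(R+)=\int_{(0,R]}x^{m-1}(m-x^2)\,dM\ge c'R^m$$
with $c'>0$. This proves the lower bound for $J$.

By Cauchy–Schwarz and differentiation of measures, $J^2\le S\,M_{\rm ac}$ almost everywhere, where $M_{\rm ac}$ is the density of the absolutely continuous part of $M$. Hence $1/S$ is locally integrable.

Suppose $S(x_0+)=0$ for some $x_0\ge0$. By (5), $S(x)=O(x-x_0)$ as $x\downarrow x_0$, which contradicts this integrability. Also $S(x_0-)\ge S(x_0+)$ by (5). Thus all one-sided limits of $S$ are positive, and the lower bound follows. ∎

Again by Cauchy–Schwarz, the measure $\tau=X-(I^2/S)\,dx$ is nonnegative. By (3),
$$X=\frac{I^2}S\,dx+\tau,\qquad N=\frac{IJ}S\,dx+x\tau,\qquad M=\frac{J^2}S\,dx+x^2\tau.\tag{8}$$

## 4. The Sturm–Liouville problem

### 4.1 Test functions

Call $R>\sqrt m$ *admissible* if $\pm R$ are not atoms of $\tau+K$. This excludes only countably many values. Fix an admissible $R$ and put
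$$b=\frac\lambda{\sqrt{R^2-m}},\qquad\lambda_R=bR+\frac{s^2}{R^2}.$$
Then $\lambda_R>\lambda$, and $\lambda_R\to\lambda$ as $R\to\infty$.

For a Lipschitz function $g$ on $[-R,R]$, define
$$f_g=\begin{cases}w^s\,g(u/w)&\text{if }|u|<Rw,\\ (|u|/R)^s\,g(\pm R)&\text{if }\pm u\ge Rw,\end{cases}$$
and
$$Q(g)=\int_{-R}^R\frac{(Sg'+sIg)^2-\lambda J^2g^2}{S}\,dx+\int_{-R}^R(s^2-\lambda x^2)g^2\,d\tau-b\sum_\pm(Jg^2)(\pm R).$$

**Lemma 6.** *The linear map $g\mapsto f_g\in H^1$ is injective, and*
$$\int|\nabla f_g|^2\le Q(g)+\lambda_R\int f_g^2 .$$

*Proof.* Write $f=f_g$. On $\{|u|<Rw\}$ we have $\nabla f=w^s(sgY+g'\nabla\xi)$. So the integral of $|\nabla f|^2-\lambda f^2$ over this set is
$$\int_{-R}^R(Sg'^2+2sIgg')\,dx+\int_{-R}^Rg^2\,(s^2\,dX-\lambda\,dM).$$
By (8), this equals $Q(g)+b\sum_\pm(Jg^2)(\pm R)$.

The set $\{|u|=Rw\}$ contributes nothing. Indeed, $M$ has no atoms at $\pm R$, and $f$ and $\nabla f$ vanish almost everywhere on $\{u=w=0\}$.

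On $T=\{|u|>Rw\}$ we have $|\nabla f|\le(s/R)|f|$. Moreover, (6) gives
$$\sum_\pm(Jg^2)(\pm R)\le R\int_Tf^2 .$$
Adding these estimates proves the inequality. Injectivity follows from $\int f^2\ge\int_{-R}^R g^2J^2/S\,dx$. ∎

It remains to find a $(k+1)$-dimensional space on which $Q\le0$.

### 4.2 A change of parameter

The measures $\tau$ and $K$ may be singular, so we reparametrize. Let $\varrho=dx+\tau+K$, and let $t\mapsto x(t)$ be the generalized inverse of a distribution function of $\varrho$. This map is continuous and nondecreasing, and it pushes $dt$ forward to $\varrho$. Each atom of $\varrho$ corresponds to an interval on which $x(t)$ is constant.

Regard $I,J,S$ as functions of $t$, interpolating their jumps linearly on those intervals. They become locally Lipschitz, the relation $S=J-xI$ persists, and $J,S$ remain positive.

A dot denotes $d/dt$. We write $\dot\tau,\dot K\in[0,1]$ for the densities $d\tau/d\varrho$ and $dK/d\varrho$ at $x(t)$. Likewise $\dot x=dx/d\varrho$ almost everywhere. Put
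$$y=\frac IJ,\qquad\beta=x+y,\qquad D=\frac SJ=1+x^2-\beta x>0,\qquad E=m-x^2,$$
and introduce the nonnegative, locally bounded rates
$$a_0=\dot x/D,\qquad a_1=\dot\tau/J,\qquad a_2=\dot K/S .$$

By (4) and (8), for almost every $t$,
$$\dot J/J=(my-x)a_0+xEa_1,\qquad\dot I/J=(my^2-1)a_0+Ea_1+Da_2 .$$
Since $1-xy=D$, it follows that $\dot y=D(-a_0+Ea_1+a_2)$. Therefore
$$\dot x=Da_0,\qquad\dot\beta=D(Ea_1+a_2).\tag{9}$$

### 4.3 The Prüfer angle

Let $t_\pm$ be the times at which $x=\pm R$. On $[t_-,t_+]$, solve the linear system
$$\dot g=\frac{v-sIg}S\,\dot x,\qquad\dot v=\frac{sIv-\lambda J^2g}S\,\dot x+(s^2-\lambda x^2)g\,\dot\tau,\tag{10}$$
with $g=1$ and $v=-bJ$ at $t_-$. The coefficients are bounded and measurable, so there is a unique Lipschitz solution, and $(g,v)$ never vanishes.

Since $|\dot g|\le\text{const}\cdot\dot x$, the function $g$ is a Lipschitz function of $x$, and $v=Sg'+sIg$ for almost every $x$. Also
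$$\frac d{dt}(gv)=\frac{v^2-\lambda J^2g^2}S\,\dot x+(s^2-\lambda x^2)g^2\,\dot\tau .\tag{11}$$
The right side is the integrand of $Q$.

Put $h=-v/J$. Using $m=2s-1$, we can rewrite (10) as
$$\dot g=-(h+syg)a_0,\qquad\dot h=\big((\beta-sy)h+\lambda g\big)a_0+\big((\lambda x^2-s^2)g-xEh\big)a_1 .$$
Where $g\ne0$, the quotient $p=h/g$ therefore satisfies $\dot p=Aa_0+Ca_1$, with
$$A=\lambda+\beta p+p^2,\qquad C=\lambda x^2-s^2-xEp .$$

For a polynomial $P$ of degree at most two in $p$, put
$$\widehat P(\varphi)=\cos^2\varphi\;P(\tan\varphi).$$
This extends to a trigonometric polynomial. Let $\varphi(t)$ be the continuous argument of $g+ih$ with $\varphi(t_-)=\arctan b$. Then
$$\dot\varphi=\widehat A(\varphi)\,a_0+\widehat C(\varphi)\,a_1 .\tag{12}$$

## 5. The barrier

In this section $x$ and $\beta$ are independent variables. Let
$$U=\{(x,\beta):D=1+x^2-\beta x>0\},\qquad B=\frac{\lambda^2+Ep^2}{2\lambda}.$$
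For each $x$, the section of $U$ is an interval containing $\beta=0$.

Write $x=-\cot\theta$ with $0<\theta<\pi$. Let $\Theta(x,0)$ be the continuous argument of $\cos k\theta+ik\sin k\theta$ that tends to $0$ as $x\to-\infty$. It tends to $k\pi$ as $x\to+\infty$. Extend $\Theta$ to $U$ by solving
$$\partial_\beta\Theta=-\widehat B(\Theta)/D .\tag{13}$$
The right side is smooth and periodic in $\Theta$, so $\Theta$ is defined and smooth on all of $U$.

**Lemma 7.** *With all hatted functions evaluated at $\Theta(x,\beta)$, the following hold on $U$.*

1. $\widehat B>0$.
2. $\widehat C+E\widehat B>0$.
3. $\widehat A-D\,\partial_x\Theta\ge0$, *with strict inequality if $\beta\ne0$.*
4. $|\Theta(-R,\beta)|<\arctan b$ *and* $|\Theta(R,\beta)-k\pi|<\arctan b$.

*Proof.* (1) We have $E=\lambda-1/\sin^2\theta$. At $\beta=0$, the quantity $\widehat B$ is therefore a positive multiple of
$$\lambda\cos^2k\theta+E\sin^2k\theta=k^2-\frac{\sin^2k\theta}{\sin^2\theta}>0 .$$
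For fixed $x$, the zeros of $\widehat B$ are stationary solutions of (13). By uniqueness, $\widehat B(\Theta)$ stays positive for all $\beta$.

(2) Completing the square and using $s=\lambda/2$ gives
$$C+EB=\frac{(Ep-\lambda x)^2}{2\lambda}+\frac{\lambda(\lambda-2)}4 .$$
Hence
$$\widehat C+E\widehat B=\frac{(E\sin\Theta-\lambda x\cos\Theta)^2}{2\lambda}+\frac{\lambda(\lambda-2)}4\cos^2\Theta\ge0 .$$
Equality would force $\cos\Theta=E=0$, and so $\widehat B=0$. This is excluded by (1).

(3) Consider $F=\widehat A/D$ and $G=-\widehat B/D$ as functions of $(x,\beta,\varphi)$, and put $Z=F(x,\beta,\Theta)-\partial_x\Theta$.

At $\beta=0$, the function $p=\tan\Theta=k\tan k\theta$ satisfies $\partial_xp=(\lambda+p^2)/(1+x^2)$. So $Z(x,0)=0$. Differentiating in $\beta$ and using (13), we get
$$\partial_\beta Z=G_\varphi Z+W,\qquad W=F_\beta-G_x+F_\varphi G-G_\varphi F .$$

Now $W\partial_\varphi$ is the Lie bracket $[\partial_\beta+G\partial_\varphi,\ \partial_x+F\partial_\varphi]$, so we may compute it in the coordinate $p=\tan\varphi$. In that coordinate the two fields are $\partial_\beta-(B/D)\partial_p$ and $\partial_x+(A/D)\partial_p$. The coefficient of $\partial_p$ in their bracket, multiplied by $\lambda D^2$, is
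$$\lambda\big[pD+xA+DB_x-(2x-\beta)B-(\beta+2p)B+AB_p\big].$$
Since $B_x=-xp^2/\lambda$ and $B_p=Ep/\lambda$, this equals
$$Dp(\lambda-xp)+(\lambda+\beta p+p^2)(\lambda x+Ep)-(x+p)(\lambda^2+Ep^2).$$
The constant and cubic terms cancel. Because $D+E=\lambda-\beta x$, the coefficient of $p$ is
$$\lambda(D+E+\beta x-\lambda)=0,$$
and the coefficient of $p^2$ is
$$x(\lambda-D-E)+\beta E=m\beta .$$

Returning to the angle, and extending by continuity across $\cos\varphi=0$, we find
$$\partial_\beta Z=G_\varphi Z+\frac{m\beta\sin^2\Theta}{\lambda D^2}.$$
The source term has the sign of $\beta$. Its zeros are isolated, because $\Theta$ is strictly monotone in $\beta$ by (1). Integrating from $\beta=0$ in either direction gives $Z>0$ for $\beta\ne0$.

(4) For $|x|>\sqrt m$, statement (1) says that $\cos\Theta\ne0$ and $|\tan\Theta|<\lambda/\sqrt{x^2-m}$. Each of the two sets $U\cap\{\pm x>\sqrt m\}$ is connected. The claim follows from the limits of $\Theta(x,0)$ as $x\to\pm\infty$. ∎

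## 6. Proof of Theorem 1

The curve $(x(t),\beta(t))$ lies in $U$. Put $\psi(t)=\Theta(x(t),\beta(t))$. By (9) and (13),
$$\dot\psi=D\,\partial_x\Theta\;a_0-\widehat B(\psi)(Ea_1+a_2)=\widehat A(\psi)a_0+\widehat C(\psi)a_1-\delta,$$
where
$$\delta=(\widehat A-D\,\partial_x\Theta)\,a_0+(\widehat C+E\widehat B)\,a_1+\widehat B\,a_2 .\tag{14}$$
Lemma 7 shows that $\delta\ge0$. Subtracting from (12) gives
$$\frac d{dt}(\varphi-\psi)=c(t)(\varphi-\psi)+\delta\tag{15}$$
for a bounded measurable function $c$.

By Lemma 7(4), $\varphi(t_-)>\psi(t_-)$. So $\varphi\ge\psi$ throughout, and in particular
$$\varphi(t_+)>k\pi-\arctan b .\tag{16}$$

Since $\varphi(t_-)\in(0,\pi/2)$, there are times $t_-=t_0<t_1<\dots<t_k<t_+$ with $\varphi(t_j)=(j-\frac12)\pi$ for $1\le j\le k$. The function $g$ vanishes at $t_1,\dots,t_k$. We choose one more time $t_{k+1}$.

* If $\varphi(t_+)\ge(k+\frac12)\pi$, choose $t_{k+1}\in(t_k,t_+]$ with $\varphi(t_{k+1})=(k+\frac12)\pi$. Then $g(t_{k+1})=0$.
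* Otherwise put $t_{k+1}=t_+$. By (16), $p(t_+)>-b$. So at $t_+$ we have $gv-bJg^2=-Jg^2(p+b)<0$.

For $0\le j\le k$, let $g_j$ equal $g$ on $[x(t_j),x(t_{j+1})]$ and zero elsewhere. These functions are Lipschitz. None is identically zero, since $\cos\varphi$ does not vanish identically on $[t_j,t_{j+1}]$. They are nonzero on disjoint sets, so they are linearly independent and orthogonal for $Q$.

Integrate (11) over $[t_j,t_{j+1}]$. The initial condition $v=-bJg$ at $t_-$ and the choice of $t_{k+1}$ give $Q(g_j)\le0$ for every $j$. Hence $Q\le0$ on a space of dimension $k+1$.

By Lemma 6 and the min–max principle, $\mu_k\le\lambda_R$. Letting $R\to\infty$ through admissible values gives $\mu_k\le k^2$. ∎

## 7. Proof of Theorem 2

Assume $\mu_k=\lambda$.

**Step 1: $\tau=0$, and $\beta=0$ for almost every $x$.** Suppose not. By (14) and the strict inequalities in Lemma 7, there is an admissible $R_0$ such that $\delta>0$ on a set of times of positive measure with $|x(t)|<R_0$. By (15), the solution of (12) that equals $\psi$ at $x=-R_0$ is strictly greater than $\psi$ at $x=R_0$.

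Consider the perturbed form
$$Q_\varepsilon(g)=Q(g)+\varepsilon\int_{-R_0}^{R_0}g^2\,dM .$$
By (8), the corresponding system is (10) with the two explicit occurrences of $\lambda$ replaced by $\lambda-\varepsilon$ where $|x|<R_0$. On that range, this adds $-\varepsilon(a_0+x^2a_1)\cos^2\varphi$ to the right side of (12). By continuous dependence, we can fix $\varepsilon>0$ so that the strict inequality at $x=R_0$ persists. This choice does not depend on $R$.

Let $R>R_0$ be admissible, and start the perturbed angle at $\arctan b$ at $x=-R$. It is at least $\psi$ at $x=-R_0$, by (15). It is therefore greater than $\psi$ at $x=R_0$, since solutions of a scalar equation remain ordered. By (15) again, it satisfies (16).

The argument of §6 now gives a $(k+1)$-dimensional space on which $Q_\varepsilon\le0$. Let $O=\{|u|<R_0w\}$, a nonempty open set. Applying Lemma 6 and letting $R\to\infty$, we see that the form
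$$\int|\nabla f|^2+\varepsilon\int_Of^2$$
has at least $k+1$ eigenvalues that are at most $\lambda$.

In the span of the corresponding eigenfunctions, choose $f\ne0$ orthogonal to the eigenfunctions of $-L$ with indices $0,\dots,k-1$. Then
$$\lambda\int f^2\le\int|\nabla f|^2\le\lambda\int f^2-\varepsilon\int_Of^2 .$$
So $f$ is an eigenfunction of $-L$ that vanishes on $O$. This contradicts unique continuation.

**Step 2: $u^2+w^2$ is constant.** By (8) and Step 1,
$$\big[|Y+\xi\omega|^2\big]=X+2xN+x^2M=\frac{J^2\beta^2}S\,dx+(1+x^2)^2\tau=0 .$$
Hence $\nabla(u^2+w^2)=2w^2(\xi\omega+Y)=0$ on $\{w>0\}$. This gradient also equals $2u\nabla u+2\nabla^2u\,\nabla u$, so it vanishes on $\{w=0\}$ too. This proves the first assertion.

**Step 3: convex domains.** Normalize $u^2+w^2=1$. On $\{w>0\}$ we have $\nabla^2u\,\omega=-u\omega$. Bochner's formula gives
$$0=\tfrac12\Delta(u^2+w^2)=|\nabla^2u|^2-u^2 .$$
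Therefore $\nabla^2u=-u\,\omega\otimes\omega$ on $\{w>0\}$. It follows that $\arcsin u$ has unit gradient and zero Hessian there. By analyticity, after a rigid motion, $u(z)=\cos z_1$ on all of $\Omega$.

The Neumann condition gives $\nu_1\sin z_1=0$ almost everywhere on $\partial\Omega$. Let $(\alpha_1,\alpha_2)$ be the projection of $\Omega$ to the first axis. A hyperplane that meets $\Omega$ meets $\partial\Omega$ in a set of surface measure zero. So $\nu_1=0$ almost everywhere on the part of $\partial\Omega$ in the slab $\alpha_1<z_1<\alpha_2$. Equivalently, $\partial_1\mathbf 1_\Omega=0$ in this slab. Thus $\Omega=(\alpha_1,\alpha_2)\times\Omega'$.

The Neumann condition on the two ends gives $\alpha_1,\alpha_2\in\pi\mathbb Z$, and $\mu_1=1$ forces $\alpha_2-\alpha_1=\pi$. The eigenvalues of this product are $j^2+\mu_i(\Omega')$ with $i,j\ge0$. Hence $\mu_k=k^2$ requires $\mu_1(\Omega')\ge k^2$. Conversely, under this condition the first $k+1$ eigenvalues of the product are $0,1,4,\dots,k^2$. ∎

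## 8. Proof of Theorem 3

Rescale so that $\mu=1$, and take $u,w$ from Lemma 4. Put $\alpha=\int u^4$ and $\gamma=\int w^4$. Testing (1) with $u^3$ and (2) with $w^3$ gives
$$\int u^2w^2=\frac\alpha3,\qquad\int w^2|\nabla w|^2\le\frac\gamma3 .$$
These two relations also appear in [10].

By (1), $u^2$ lies in the domain of $L$, and $-L(u^2)=2(u^2-w^2)$. Hence $(4+L)(u^2)=2(u^2+w^2)$. Expanding the square,
$$\int|\nabla(u^2+w^2)|^2\le\frac{4\alpha}3+4\Big(\frac\alpha3-\gamma\Big)+\frac{4\gamma}3=\frac83(\alpha-\gamma).$$

Let $\sigma$ be the spectral measure of $u^2$ for $-L$. The preceding formulas give
$$\int t(4-t)\,d\sigma=4(\alpha-\gamma),\qquad\int t(4-t)^2\,d\sigma\le\frac{32}3(\alpha-\gamma).$$
Taking eight times the first relation minus three times the second, we obtain
$$\int t(4-t)(3t-4)\,d\sigma\ge0 .$$

Suppose there is no eigenvalue in $(\frac43,4]$. Then the integrand is negative on the spectrum except at $0$ and $\frac43$, so $\sigma$ is supported on those two points. The mean of $\sigma$ is $\int|\nabla(u^2)|^2\big/\int u^4=\frac43$, which forces $\sigma(\{0\})=0$. This is impossible because $\int u^2>0$. ∎
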